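\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{xcolor}
\usepackage{ytableau}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\QB}{\mathtt{QBallot}}
\newcommand{\PB}{\mathtt{PBallot}}
\newcommand{\QR}{\mathtt{QReg}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\hh}{\mathsf{h}}

\begin{document}
\pagestyle{plain}

\title{Regulated genomic tableaux and the $K$-theory of Lagrangian Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Littlewood-Richardson rule for the $K$-theory of Lagrangian Grassmannians, extending the Pieri rule of [Buch-Ravikumar '12]. The structure constants count those \emph{ballot genomic $Q$-tableaux} of [Pechenik-Yong '17] that obey an explicit condition on genes with both primed and unprimed boxes. The three bounds conjectured by Pechenik and Yong follow. We strengthen one of them: the power-of-two identity between the cohomology of Lagrangian and of maximal orthogonal Grassmannians persists in $K$-theory as an inequality.
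\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{History and overview}
In cohomology, one shifted Littlewood-Richardson rule \cite{St} serves both the maximal orthogonal and the Lagrangian Grassmannian \cite{Pr}, since their structure constants differ by powers of $2$. In $K$-theory the two spaces behave differently. After A.~Buch's rule for ordinary Grassmannians \cite{Bu}, a rule for the orthogonal case was conjectured in \cite{TY} and proved in \cite{CTY} using \cite{BR}; see also \cite{BS}. O.~Pechenik and A.~Yong \cite{PY} gave rules for both of these spaces in terms of \emph{genomic tableaux}.

For the Lagrangian Grassmannian, the signs of the structure constants are given by M.~Brion's theorem \cite{Br}, and A.~Buch and V.~Ravikumar \cite{BR} found a Pieri rule. In \cite[\S8]{PY}, upper and lower bounds were conjectured, and the problem was posed of finding a set of tableaux between them that gives the exact answer. Later work has used the $GQ$-functions of T.~Ikeda and H.~Naruse \cite{IN}, which represent the Schubert classes. These have a signed expansion into their orthogonal counterparts \cite{CM}, and their products expand finitely \cite{LM}. A rule for products in which one factor has trapezoid shape is conjectured in \cite{AHHP}, and its one-row case is proved in \cite{Ar}. To our knowledge, no rule for general products has been proved or conjectured.

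We give such a rule, in the form requested in \cite{PY}.

\subsection{Regulated tableaux}
We recall the definitions of \cite[\S7]{PY}. Partitions are strict and diagrams are shifted, with boxes $(r,c)$ in matrix coordinates, $r\le c$. A {\bf $Q$-tableau} is a weakly increasing filling of $\nu/\lambda$ by $1'<1<2'<2<\cdots$ with no primed letter repeated in a row, no unprimed letter repeated in a column, and no primes on the diagonal. The boxes containing $i'$ or $i$ form {\bf family} $i$. List them by taking the $i'$'s from top to bottom and then the $i$'s from left to right. A {\bf genomic $Q$-tableau} cuts each list into intervals, called {\bf genes}, so that two boxes of a gene with the same entry never share a row or column. It has {\bf content} $\mu$ if family $i$ has $\mu_i$ genes.

The {\bf row word} of a tableau is read along rows from right to left, starting with the top row. A {\bf genotype} is a subword $w$ that uses one box of each gene. Form $\hat w$ by reversing $w$ and substituting $j'\mapsto j$ and $j\mapsto (j+1)'$. The tableau is {\bf ballot} if, for every genotype $w$, each letter $j$ or $j'$ of $w\hat w$ with $j\ge2$ is preceded by strictly more unprimed $(j-1)$'s than unprimed $j$'s. Let $\QB_\mu(\nu/\lambda)$ be the set of ballot genomic $Q$-tableaux of shape $\nu/\lambda$ and content $\mu$.

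Our new condition is as follows. Name the genes of family $i$ as $(i,1),\dots,(i,\mu_i)$, starting from the \emph{end} of the list. A {\bf couple} is a pair of genes
\[(A,B)=\big((i,k+1),\,(i+1,k)\big).\]
If row $i$ of the shifted diagram of $\mu$ is labeled by the genes of family $i$, then $A$ sits directly above $B$. As the row word is read,
\begin{itemize}
\item $B$ becomes {\bf silenced from above} once we have seen a primed box of $A$ and, later, an unprimed box of $A$;
\item $A$ becomes {\bf silenced from below} once we have seen an unprimed box of $B$ and, later, a primed box of $B$.
\end{itemize}
A ballot genomic $Q$-tableau is {\bf regulated} if:
\begin{itemize}
\item[(R.1)] no box of a gene is read after that gene has become silenced; and
\item[(R.2)] a gene silenced from above has only primed boxes, while a gene silenced from below, but not from above, has only unprimed boxes.
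\end{itemize}
Write $\QR_\mu(\nu/\lambda)$ for the set of regulated tableaux in $\QB_\mu(\nu/\lambda)$.

\subsection{Genomic rules in Schubert calculus}
Let $Z={\rm LG}(n,2n)$ and $Y={\rm OG}(n,2n+1)$. In each, the Schubert varieties are indexed by strict partitions with largest part at most $n$. Define integers by
\[[\mathcal O_{Z_\lambda}]\cdot[\mathcal O_{Z_\mu}]=\sum_\nu c_{\lambda,\mu}^\nu[\mathcal O_{Z_\nu}]
\quad\text{and}\quad
[\mathcal O_{Y_\lambda}]\cdot[\mathcal O_{Y_\mu}]=\sum_\nu b_{\lambda,\mu}^\nu[\mathcal O_{Y_\nu}]\]
in the Grothendieck rings $K^0(Z)$ and $K^0(Y)$.

\begin{theorem}[LG Genomic Littlewood-Richardson rule]\label{thm:main}
For all $\lambda,\mu,\nu$,
\[c_{\lambda,\mu}^\nu=(-1)^{|\nu|-|\lambda|-|\mu|}\,\#\QR_\mu(\nu/\lambda).\]
\end{theorem}

By \cite{IN}, the same numbers multiply the $GQ$-functions.

\begin{example}
Let $\lambda=(3,1)$, $\mu=(2,1)$ and $\nu=(4,3,1)$, as in \cite[Example~8.5]{PY}. Write $i_k$ or $i_k'$ in the boxes of gene $(i,k)$. The six ballot tableaux are
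\ytableausetup{boxsize=1.4em,aligntableaux=center}
\[\begin{ytableau}
*(lightgray)&*(lightgray)&*(lightgray)&1_1\\
\none&*(lightgray)&\alpha&\beta\\
\none&\none&\gamma
\end{ytableau}
\qquad
(\alpha,\beta,\gamma)=
\begin{array}{lll}
(1_2',2_1,1_2),&(1_2',2_1',1_2),&(1_2,2_1,2_1),\\
(1_2,2_1',2_1),&(1_2',2_1,2_1),&(1_2',2_1',2_1).
\end{array}\]
In the first two, gene $(2,1)$ is silenced from above, so the first violates (R.2). The other five tableaux are regulated, and $c_{\lambda,\mu}^\nu=-5$. \qed
\end{example}

Let $\QB^\dagger_\mu(\nu/\lambda)$ consist of the ballot tableaux in which no gene has both primed and unprimed boxes. Let $\PB_\mu(\nu/\lambda)$ be the set of ballot genomic $P$-tableaux of \cite{PY}; the properties we need are recalled in Section~\ref{sec:OG}. Write $\ell(\lambda)$ for the number of parts of $\lambda$.

\begin{theorem}\label{thm:bounds}
We have
\[\PB_\mu(\nu/\lambda)\cup\QB^\dagger_\mu(\nu/\lambda)\subseteq\QR_\mu(\nu/\lambda)\subseteq\QB_\mu(\nu/\lambda).\]
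Hence $|b_{\lambda,\mu}^\nu|\le|c_{\lambda,\mu}^\nu|$ and $\#\QB^\dagger_\mu(\nu/\lambda)\le|c_{\lambda,\mu}^\nu|\le\#\QB_\mu(\nu/\lambda)$. Moreover,
\begin{equation}\label{eq:power}
|c_{\lambda,\mu}^\nu|\ \ge\ 2^{\ell(\lambda)+\ell(\mu)-\ell(\nu)}\,|b_{\lambda,\mu}^\nu|.
\end{equation}
\end{theorem}

This proves Conjectures~8.3, 8.4 and~8.8 of \cite{PY}. When $|\nu|=|\lambda|+|\mu|$, \eqref{eq:power} is the classical equality, so the power of $2$ cannot be improved in general.

The proof of Theorem~\ref{thm:main} has three steps.
\begin{enumerate}
\item Being regulated is invariant under Knuth moves (Section~\ref{sec:words}).
\item A \emph{jeu de taquin} with a new rule at the diagonal shows that our rule commutes with multiplication by the Schubert divisor (Section~\ref{sec:jdt}).
\item Any two tableau rules that commute with the divisor commute with each other. This reduces the theorem to the Pieri rule (Section~\ref{sec:proof}).
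\end{enumerate}
Away from the diagonal, our slides are those of H.~Thomas and A.~Yong \cite{TY}. Deducing a general rule from a Pieri rule follows \cite{TY,CTY}, and the use of Knuth-invariant conditions on words follows \cite{BS,PY}. Step (3) is in the spirit of the divisor recurrence of equivariant Schubert calculus \cite{KT}, although we use no equivariant parameters. We do not address equivariant or quantum $K$-theory.

\section{$K$-standardization}\label{sec:std}

Fix a nonempty $\mu$ and put $\ell=\ell(\mu)$. Order the genes partially by $(i,k)\le(j,m)$ if $i\le j$ and $k\le m$. Each gene $G=(i,k)$ has a {\bf primed letter} $p_G=p_{i,k}$ and an {\bf unprimed letter} $u_G=u_{i,k}$. The symbol $x_G$ stands for either one. Order these letters by
\[p_{1,\mu_1}<u_{1,\mu_1}<\dots<p_{1,1}<u_{1,1}<p_{2,\mu_2}<u_{2,\mu_2}<\dots<p_{\ell,1}<u_{\ell,1}.\]
Subwords need not be consecutive. A gene is {\bf mixed} in a word if both its letters occur, and {\bf pure} otherwise.

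Call a word {\bf ballot} if it contains a letter of every gene and has none of the following subwords:
\begin{itemize}
\item[(B.1)] $u_H\,x_G$ or $p_G\,x_H$, for genes $G<H$;
\item[(B.2)] $u_B\,p_{i+1,m}\,x_A$ with $m>k$, or $p_A\,u_{i,m}\,x_B$ with $m\le k$, for a couple $(A,B)=((i,k+1),(i+1,k))$;
\item[(B.3)] $p_{i+1,m}\,x_{i,1}$.
\end{itemize}
We regard (B.3) as the case $k=0$ of (B.2), with a fictitious letter $u_{i+1,0}$ at the start of the word. The letters of each forbidden subword come from distinct genes. So a word containing every gene is ballot if and only if all its genotypes are.

An {\bf increasing tableau} is a filling that strictly increases along rows and columns.

\begin{lemma}\label{lem:std}
Write $p_G$ in each primed box and $u_G$ in each unprimed box of each gene $G$. This is a bijection from $\QB_\mu(\nu/\lambda)$ to the increasing tableaux of shape $\nu/\lambda$ with unprimed diagonal and ballot row word.
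\end{lemma}
\begin{proof}
In a $Q$-tableau, the primed boxes of a family are read in list order and the unprimed boxes in reverse list order. Hence a genomic $Q$-tableau gives an increasing tableau satisfying (B.1) for $G,H$ in the same family. Conversely, in such an increasing tableau two unprimed letters of a family cannot share a column, two primed letters of a family cannot share a row, and the genes are intervals in the correct order. It remains to compare the two notions of ballotness for a genotype $w$.

Each gene contributes exactly one unprimed letter to $w\hat w$, and $(i,k)$ contributes the $k$th unprimed $i$. Condition (B.1) says that the contribution of $G$ precedes that of $H$ whenever $G<H$. This is the ballot condition at the unprimed letters of $w\hat w$. Assume it holds.

A letter $(i+1)'$ of $w\hat w$ comes from some $p_{i+1,m}$ in the first half, or from some $u_{i,m}$ in the second half. It is harmless if $i=\ell$. For $i<\ell$, it violates the ballot condition exactly when, for some $0\le k\le\mu_{i+1}$, it lies after the contribution of $B=(i+1,k)$ and before that of $A=(i,k+1)$. Here $A$ exists because $\mu$ is strict. In the first half, this means that $w$ contains $u_B\,p_{i+1,m}$ and that either $u_A$ follows or $p_A$ occurs. In the latter case $p_A$ follows too, by (B.1). In the second half, it similarly means that $w$ contains $p_A\,u_{i,m}\,x_B$. These are the subwords (B.2) and (B.3).
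\end{proof}

From now on we identify the two kinds of tableaux.

\section{Genomic words and Knuth equivalence}\label{sec:words}

Part (I) below is a form of the familiar freedom to prime the last letter of a family in the rule of \cite{St}.

\begin{lemma}\label{lem:last}
Let $v$ be a ballot word with exactly one letter of each gene.
\begin{itemize}
\item[(I)] If $x_G$ is the last letter of its family in $v$, then $v$ remains ballot when this letter is moved to the right or exchanged for the other letter of $G$.
\item[(II)] If $(A,B)$ is a couple and $p_A,u_B$ occur in $v$, then each is the last letter of its family.
\end{itemize}
\end{lemma}
\begin{proof}
(I) Let $G=(i,k)$. We claim that all genes comparable to $G$ precede it, the smaller ones being unprimed and the larger ones primed. By (B.1), it suffices to show that $(i\pm1,k)$ precede $G$ when they exist. If $x_G=u_G$, then (B.1) gives this for $(i-1,k)$. If $(i+1,k)$ exists, so does $(i,k+1)$; then $v$ contains $p_{i,k+1}u_G$, and (B.2) applies. If $x_G=p_G$, use (B.1) for $(i+1,k)$, and apply (B.2) or (B.3) to $u_{i,k-1}p_G$ for $(i-1,k)$.

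By the claim, (B.1) survives the change. The new letter cannot be the first or middle letter of a subword (B.2), since the next letter would belong to a gene comparable to $G$. If it is the final letter, then the middle letter belongs to a gene comparable to $G$, so a forbidden subword was already present in $v$. This includes the case (B.3).

(II) Let $A=(i,k+1)$. For $m\le k$, (B.1) shows that $(i,m)$ is unprimed and precedes $u_B$. By (B.2) it precedes $p_A$. For $m>k+1$, the gene $(i,m)$ precedes $p_A$ by (B.1). The argument for $u_B$ is symmetric.
\end{proof}

A ballot word is {\bf sound} if:
\begin{itemize}
\item[(S.1)] it has no subword $u_B\,p_B\,x_A$ or $p_A\,u_A\,x_B$, for a couple $(A,B)$; and
\item[(S.2)] every silenced gene is pure.
\end{itemize}
Thus a word is regulated when it is sound and satisfies (R.2). Note that every subword forbidden by (B.1)--(B.3) or (S.1) is strictly monotone. Also, deleting a letter from a sound word leaves a sound word, provided every gene still occurs.

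A {\bf Knuth move} is a replacement of consecutive letters
\[y\,x\,z\leftrightarrow y\,z\,x\qquad\text{or}\qquad x\,z\,y\leftrightarrow z\,x\,y,\qquad x<y<z.\]
We write $\equiv$ for the equivalence relation that these moves generate.

\begin{theorem}\label{thm:knuth}
Knuth moves preserve soundness. They also preserve the sets of genes silenced from above and from below.
\end{theorem}
\begin{proof}
The letters $p_G,u_G$ are adjacent in the alphabet, so no move exchanges them. This proves the second assertion, and shows that (S.2) is preserved.

Suppose $w$ is sound and a move exchanging $x$ and $z$ creates a forbidden subword. Then $x$ and $z$ are consecutive in that subword. For (B.1) we may assume that $H$ covers $G$, and that the two letters are both primed or both unprimed, since the other cases depend only on which letters occur.

First suppose the subword is decreasing. Then $w$ contains $yxz$ or $xzy$ as consecutive letters. We say that $y$ \emph{precedes} or \emph{follows}, accordingly.

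\smallskip\noindent
{\sf (Case 1: $x=p_{i,k+1}$, $z=p_{i,k}$)}: Then $y=u_{i,k+1}$, which cannot occur together with $z$.

\smallskip\noindent
{\sf (Case 2: $x=u_{i,k}$, $z=u_{i+1,k}$)}: By (B.1) there are three possibilities for $y$. If $y=u_{i,m}$ with $m<k$, then $y$ precedes, and (B.1) forces a letter of $(i+1,m)$ between $y$ and $z$. This is impossible. If $y=u_{i+1,m}$ with $m>k$, then $y$ follows, and a letter of $(i,m)$ is forced between $x$ and $y$, which is again impossible.

Finally let $y=p_{i+1,m}$ with $m\ge k$. If $y$ precedes, then $u_{i+1,k-1}\,y\,x$ violates (B.2) or (B.3). If $y$ follows, then by (B.2) and (S.1) no letter of $(i,k+1)$ comes after $zy$. So these letters come before $x$, and they are primed by (B.1). Now $p_{i,k+1}\,x\,z$ violates (B.2).

\smallskip
In the remaining cases, $A=(i,k+1)$ and $B=(i+1,k)$.

\smallskip\noindent
{\sf (Case 3: $x=p_{i+1,m}$ with $m>k$, $z=u_B$, and some $x_A$ comes later)}: Either $y=p_{i+1,j}$ with $k\le j<m$, or $y=u_{i+1,j}$ with $j>k$. In both cases $y$ follows, by (B.1). In the first, $z\,y\,x_A$ violates (B.2) or (S.1). In the second, $y\,x_A$ violates (B.1).

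\smallskip\noindent
{\sf (Case 4: $x=x_A$, $z=p_{i+1,m}$ with $m\ge k$, and $u_B$ comes earlier or $k=0$)}: If $y$ belongs to $(i,j)$ with $j\le k$, then $u_B\,y$ violates (B.1). If $y$ belongs to $(i+1,j)$ with $j>m$, then $y$ is primed and precedes, so $u_B\,y\,x$ violates (B.2) or (B.3). Otherwise $x=p_A$ and $y=u_A$. If $m>k$, then $xz$ violates (B.1). If $m=k$, then $A$ is mixed and silenced, contrary to (S.2).

\smallskip
The substitution $(i,k)\mapsto(-i,-k)$, $p\leftrightarrow u$ reverses the alphabet and exchanges the increasing and decreasing types of forbidden subword. It turns the arguments above into arguments for increasing subwords. The only point to check is that the genes used in the image of Case~2 exist. There $w$ contains $p_{i+1,k}\,p_{i,k}$. So $k\ge2$ by (B.3), and both $(i+1,k-1)$ and $(i,k+1)$ are genes.
\end{proof}

\section{Genomic jeu de taquin}\label{sec:jdt}

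\subsection{Readings and holes}
A {\bf reading} of a filling lists its letters so that each box comes before all other boxes weakly southwest of it. The row word is a reading. So is the column word, read down columns from right to left. Any diagonal box can be read last. The next lemma is standard; cf.\ \cite[\S5]{BS}.

\begin{lemma}\label{lem:readings}
Let $S$ be a set of boxes such that $(r,c),(r',c')\in S$ with $r<r'$ and $c<c'$ implies $(r,c')\in S$. Fill $S$ so that entries strictly increase from any box to any other box weakly southeast of it. Then all readings are Knuth equivalent.
\end{lemma}
\begin{proof}
Deleting the last box of a reading preserves the hypotheses. By induction, readings with the same last box are equivalent. Let $\mathsf a\ne\mathsf b$ be boxes that can be read last, with $\mathsf a$ strictly northwest of $\mathsf b$. Among the other boxes of $S$ in the rectangle they span, choose a southwest-most one, $\mathsf c$. A box of $S$ outside the rectangle and weakly southwest of $\mathsf c$ would be weakly southwest of $\mathsf a$ or $\mathsf b$, so there is none. Hence some reading ends with $\mathsf{cab}$, and a Knuth move turns it into one ending with $\mathsf{cba}$.
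\end{proof}

The lemma applies to every increasing tableau of shifted skew shape. It also gives two identities. Let $y_1<\dots<y_q$ and $z_1<\dots<z_q$ with $y_t<z_t$ for all $t$, and put $\by=y_q\cdots y_1$ and $\bz=z_q\cdots z_1$. Then
\begin{align}
\by\,x\,\bz&\equiv\by\,\bz\,x\qquad\text{if }x<y_1,\label{eq:T1}\\
x\,\by\,\bz&\equiv\by\,x\,\bz\qquad\text{if }x>z_q.\label{eq:T2}
\end{align}
The sides of \eqref{eq:T1} are readings of one two-row filling. Reversing both the words and the alphabet gives \eqref{eq:T2}.

A {\bf cut} $s$ is a gap in the alphabet, possibly at either end. The cuts just below and just above a letter $x$ are $x^-$ and $x^+$. An {\bf $s$-tableau} is a filling of $\nu/\lambda$ by letters and a symbol $\bullet$ that is increasing when $\bullet$ is placed at $s$. Boxes containing $\bullet$ are {\bf holes}. No hole is weakly southeast of another. Readings skip the holes, and they need \emph{not} be Knuth equivalent, so we keep track of all of them. For a letter $y$, let $U\cdot y$ be the set of words $vy$ with $v$ a reading of $U$.

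Consider words with a fixed set of letters. A {\bf test} is a property of such words that is invariant under Knuth moves and is equivalent to avoiding some set of strictly monotone subwords of length at most $3$. A filling, or a set $U\cdot y$, {\bf passes} if all its words have the property. By Theorem~\ref{thm:knuth}, soundness is a test. So is the property that a given gene is not silenced from a given side. Applying a test to $wy$, for fixed $y$, is a test of $w$.

In a weakly increasing filling, an increasing word is a subword of some reading exactly when its letters can be found in successively lower rows, that is, when it is a subword of the row word. Likewise, a decreasing word is a subword of some reading exactly when its letters can be found in columns successively further left.

\begin{lemma}\label{lem:copy}
Let $U$ be an $s$-tableau, where $s=x^\pm$. Let $U^\hh$ be obtained by writing $x$ in a hole $\hh$.
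\begin{itemize}
\item[(I)] If $\hh$ is off the diagonal and shares an edge with a box containing $x$, then $U^\hh$ and $U$ pass the same tests.
\item[(II)] If $\hh$ is on the diagonal, then $U^\hh$ and $U\cdot x$ pass the same tests.
\end{itemize}
\end{lemma}
\begin{proof}
If $U^\hh$ passes, then so does $U$ in (I), and so does $U\cdot x$ in (II). For the converses, we must show that $U^\hh$ has no forbidden subword. The reflection $(r,c)\mapsto(-c,-r)$, combined with reversal of the alphabet, preserves readings and the diagonal. It exchanges rows with columns, and increasing words with decreasing words. So we need only treat an increasing subword $\omega$ of the row word of $U^\hh$. We may assume that $\omega$ does not occur in $U$. Then $\omega$ uses $\hh$, and the row of $\hh$ contains no other $x$. It suffices to find a word that passes the test and contains $\omega$.

(I) The neighboring $x$ lies directly below or above $\hh$. Say these two boxes are in rows $r,r+1$ and column $c$. In the readings below, $\pi$ contains the row word of the rows above $r$, and $\sigma$ contains the row word of the rows below $r+1$.

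\smallskip\noindent
{\sf (Case 1: $\hh=(r,c)$)}: As $\omega$ does not occur in $U$, its letter after $x$ lies in row $r+1$, right of column $c$. Let $z_1,\dots,z_q$ be the letters in that part of row $r+1$, and $y_1,\dots,y_q$ the letters above them. Then $U$ has a reading $\pi\,\by\,\bz\,x\,\sigma$. By \eqref{eq:T1}, the word $\pi\,\by\,x\,\bz\,\sigma$ passes, and it contains $\omega$.

\smallskip\noindent
{\sf (Case 2: $\hh=(r+1,c)$)}: Now the letter $e$ before $x$ in $\omega$ lies in row $r$, left of column $c$. Let $y_1,\dots,y_q$ be the off-diagonal letters in that part of row $r$, and $z_1,\dots,z_q$ the letters below them. Then $z_q<x$, and $U$ has a reading $\pi\,x\,\by\,\bz\,\sigma$. By \eqref{eq:T2}, the word $\pi\,\by\,x\,\bz\,\sigma$ passes. It contains $\omega$ unless $e$ lies in the diagonal box $(r,r)$.

Suppose $e$ lies there. Since $\hh$ is off the diagonal, $q\ge1$ and $z_1$ lies in $(r+1,r+1)$. Write $\bz=\bz_0z_1$, and now let $\sigma$ be exactly the row word of the lower rows. Consider
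\[w_1=\pi\,x\,\by\,\bz_0\,e\,z_1\,\sigma,\qquad
w_2=\pi\,\by\,x\,\bz_0\,z_1\,e\,\sigma,\qquad
w_3=\pi\,\by\,x\,\bz_0\,e\,z_1\,\sigma.\]
The word $w_1$ is a reading of $U$, and $w_2$ is equivalent to a reading by \eqref{eq:T2}. A subword of $w_3$ of length at most $3$ cannot use all of $e$, $z_1$, $x$ and a letter of $\by$. So it is a subword of $w_1$ or $w_2$, and therefore $w_3$ passes. Apply \eqref{eq:T1} with lower row $z_2,\dots,z_q,x$ to get $w_3\equiv\pi\,\by\,e\,x\,\bz_0\,z_1\,\sigma$. This word contains $\omega$.

\smallskip
(II) Let $\hh=(j,j)$. Rows $j,j+1,\dots$ of $U^\hh$ form an increasing tableau without holes. By Lemma~\ref{lem:readings}, its row word is equivalent to a reading that ends at $\hh$. So the row word of $U^\hh$ is equivalent to a word of $U\cdot x$.
\end{proof}

\subsection{Live letters}
Say that $U$, or $U\cdot y$, is ballot or sound if all its words are. A gene is silenced in it if it is silenced in at least one of its words. In a sound tableau a silenced gene has no diagonal box, by (S.1).

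A gene can be silenced from both sides. For example, this happens to $(2,2)$ in the regulated word
\[u_{1,1}\,u_{2,1}\,u_{1,2}\,p_{1,3}\,p_{2,2}\,u_{1,3}\,u_{3,1}\,p_{3,1}.\]
Condition (R.2) makes such a gene primed, but we will need to vary this convention during a slide. For $1\le i\le\ell+1$, put $f_i(U)=1$ if $U$ is sound and
\begin{itemize}
\item genes silenced only from above are primed;
\item genes silenced only from below are unprimed; and
\item genes silenced from both sides are primed in families less than $i$, and unprimed in the other families.
\end{itemize}
Put $f_i(U)=0$ otherwise, and define $f_i(U\cdot y)$ in the same way. These numbers are determined by the letters that occur and the tests that are passed. A tableau without holes has a regulated row word exactly when $f_{\ell+1}=1$.

\begin{lemma}\label{lem:relabel}
Suppose $s$ does not separate the two letters of a gene. Priming the genes of family $i$ that are silenced from both sides is a bijection from $s$-tableaux with $f_i=1$ to $s$-tableaux with $f_{i+1}=1$. It changes neither the diagonal nor the silenced genes.
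\end{lemma}
\begin{proof}
Such a gene $G$ is pure, and belongs to couples $(A,G)$ and $(G,B)$ with $A$ and $B$ mixed. Whether $G$ is primed or not, Lemma~\ref{lem:last}(II) shows that it is last in its family in every genotype of every reading. (The choices in the other families may be altered to include $p_A$ and $u_B$.) By Lemma~\ref{lem:last}(I), exchanging its letter preserves ballotness. Conditions (S.1) and (S.2) are unaffected.
\end{proof}

Let $U$ be sound. By Lemma~\ref{lem:last}(I), $U\cdot p_G$ is ballot if and only if $U\cdot u_G$ is. Call $G$ {\bf open} if this holds and $G$ is not silenced. Call a couple $(A,B)$ {\bf tight} if $p_A$ and $u_B$ occur in $U$ and neither gene is silenced. The {\bf live} letters are the letters of open genes, except for $u_A$ and $p_B$ when $(A,B)$ is tight.

\begin{lemma}\label{lem:live}
Let $U$ be an $s$-tableau, assumed sound in {\rm(I)--(III)}.
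\begin{itemize}
\item[(I)] Listed in increasing order, the live letters fall into consecutive pairs. These are $p_A,u_B$ for each tight couple, and $p_G,u_G$ for each other open gene.
\item[(II)] If $y$ is live, then $U\cdot y$ is sound.
\item[(III)] If $U\cdot y$ is sound and has the same silenced genes as $U$, then $y$ is live. In particular, a letter in a box that can be read last is live.
\item[(IV)] Suppose $U$ contains every gene and $y$ is in family $i$. Then $f_i(U\cdot y)=1$ if and only if $f_i(U)=1$ and $y$ is live.
\item[(V)] If $G$ does not occur in $U$, then $f_i(U\cdot p_G)=f_i(U\cdot u_G)$, and $f_i(U\cdot y)=0$ for all other $y$.
\end{itemize}
\end{lemma}
\begin{proof}
(I) Both genes of a tight couple $(A,B)$ are open, by the two parts of Lemma~\ref{lem:last}. A gene whose letters lie between those of $A$ and $B$ is less than $B$ or greater than $A$, so it is not open, by (B.1). A gene in two tight couples would be mixed, and would then silence one of its two partners. So the tight couples are disjoint, and (I) follows.

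For (II)--(IV), take $y=u_G$ with $G$ in family $i$; primed letters are treated symmetrically. Suppose $U$ is sound. Then $U\cdot y$ is ballot and satisfies (S.1) exactly when $G$ is open. Appending $y$ can change the silencing in only one way: if $p_G$ occurs and $(G,B)$ is a couple, then $B$ becomes silenced from above. If $G$ is open, there are three possibilities for this $B$.
\begin{itemize}
\item $B$ was already silenced. Then it is pure. Since it is in family $i+1$, the letter that $f_i$ prescribes for it does not change.
\item $B$ was not silenced and $u_B$ does not occur. Then $B$ is pure and primed, as $f_i$ requires.
\item $B$ was not silenced and $u_B$ occurs, so $(G,B)$ is tight. Then $B$ is newly silenced, and $f_i(U\cdot y)=0$.
\end{itemize}
This proves (II) and (III). If $U$ contains every gene and $U\cdot y$ is sound, then $U$ is sound, so the same list proves (IV).

(V) The appended letter must belong to $G$. Then $G$ is pure and silences nothing. If $G$ is silenced, both letters violate (S.1). Otherwise apply Lemma~\ref{lem:last}(I).
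\end{proof}

\subsection{Sliding}
We use matrices indexed by all strict partitions, whose $(\lambda,\nu)$ entry vanishes unless $\lambda\subseteq\nu$. Products of such matrices involve only finite sums. A {\bf rook strip} is a possibly empty skew shape with no two boxes in a row or column. Define:
\begin{itemize}
\item $R(\lambda,\nu)=1$ if $\nu/\lambda$ is a rook strip, and $0$ otherwise;
\item $R_0(\lambda,\nu)=1$ if $\nu/\lambda$ is a rook strip with no diagonal box, and $0$ otherwise;
\item $D_\mu(\lambda,\nu)=\#\QR_\mu(\nu/\lambda)$; and
\item $D'_\mu(\lambda,\nu)$ is the number of increasing tableaux of shape $\nu/\lambda$ with regulated row word and \emph{primed} diagonal.
\end{itemize}
The matrix $C=R_0R$ equals $1+D_{(1)}$.

\begin{proposition}\label{prop:commute}
$R_0D_\mu'=D_\mu R_0$ and $RD_\mu=D_\mu'R$. Consequently $CD_\mu=D_\mu C$.
\end{proposition}
\begin{proof}
The last assertion follows from $R_0RD_\mu=R_0D'_\mu R=D_\mu R_0R$. We prove the two identities together, at a fixed entry $(\lambda,\nu)$. For the first identity, call primed letters {\bf old} and unprimed letters {\bf new}. For the second, do the opposite.

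A {\bf stage} is a pair $(i,s)$, where $s$ is a cut adjacent to a letter of family $i$. A {\bf state} at this stage is an $s$-tableau of shape $\nu/\lambda$ whose diagonal letters less than $s$ are new and whose diagonal letters greater than $s$ are old. We assign weights to states, and show that the total weight is the same at all stages.

\smallskip\noindent
{\sf (The weights)}: Let $\tau_j(U)=1$ if $f_i(U)=1$ and $U$ has a tight couple in families $j,j+1$. Let $\tau_j(U)=0$ otherwise. Put
\[\phi_s(U)=\tau_{i-1}(U)+\sum_{p_{i,k}<s}f_i(U\cdot p_{i,k})-\sum_{u_{i,k}<s}f_i(U\cdot u_{i,k}).\]
Set $\psi_s=\phi_s$ for the first identity and $\psi_s=f_i-\phi_s$ for the second. The weight of a state $U$ is $\psi_s(U)$ if it has a diagonal hole, and $f_i(U)$ otherwise. Weights may be negative.

Write $[\,\cdot\,]$ for the indicator of a statement. For $x$ in family $i$, the definition gives
\begin{equation}\label{eq:jump}
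\psi_{x^-}(U)+[x\text{ old}]\,f_i(U\cdot x)=\psi_{x^+}(U)+[x\text{ new}]\,f_i(U\cdot x).
\end{equation}
If $f_i(U)=1$, then by Lemma~\ref{lem:live}(I) and (IV), $\phi_s(U)\in\{0,1\}$ is the parity of the number of live letters less than $s$. Hence:
\begin{itemize}
\item[(a)] If $f_i(U)=1$ and $y$ is the first live letter after $s$, then $\psi_s(U)=[y\text{ new}]$. If instead $y$ is the last live letter before $s$, then $\psi_s(U)=[y\text{ old}]$.
\end{itemize}
Lemma~\ref{lem:live}(IV) and (V) give:
\begin{itemize}
\item[(b)] If $f_i(U)=0$, then $\psi_s(U)=0$, unless $s$ separates the two letters of a gene that does not occur in $U$.
\end{itemize}

\smallskip\noindent
{\sf (Changing families)}: At the cut $s$ following family $i$, we have $\phi_s=\tau_i$, and only states with $f_i=1$ contribute. Lemma~\ref{lem:relabel} preserves tight couples. So the stages $(i,s)$ and $(i+1,s)$ have the same total weight.

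At the first and last stages, $\phi_s=0$, and the holes form a rook strip along the inner or outer boundary, respectively. A diagonal hole is thus excluded for the first identity and allowed for the second. By Lemmas~\ref{lem:readings} and~\ref{lem:relabel}, the total weights at these two stages are the left and right sides of the identity.

\smallskip\noindent
{\sf (Passing a letter)}: It remains to compare $(i,x^-)$ with $(i,x^+)$ for a letter $x$ of family $i$. Let $\Gamma$ be the set of boxes containing $\bullet$ or $x$. It is a skew shape with no chain of three boxes, so it has at most one diagonal box. Fix $\Gamma$, the entries outside $\Gamma$, and the entries of the one-box components of $\Gamma$ that are off the diagonal.

Each larger component has exactly one filling at $x^-$ and one at $x^+$. They differ by exchanging $\bullet$ and $x$, as in \cite{TY}. Let $U$ and $V$ be the resulting fillings at $x^-$ and $x^+$. If the diagonal box is a component by itself, let it be a hole in both. Let $W$ be obtained by filling the larger components entirely with $x$. A forbidden subword uses $x$ at most once, so Lemma~\ref{lem:copy} can be applied one hole at a time.

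\smallskip\noindent
{\sf (Case 1: no larger component meets the diagonal)}: By Lemma~\ref{lem:copy}(I), the fillings $U,W,V$ pass the same tests. If $\Gamma$ has no diagonal box, then $U$ and $V$ have equal weights. Otherwise that box can hold $\bullet$ at either stage. It can hold $x$ at $x^-$ if $x$ is old, and at $x^+$ if $x$ is new. By Lemma~\ref{lem:copy}(II), the two total weights are the two sides of \eqref{eq:jump}.

\smallskip\noindent
{\sf (Case 2: $(j,j),(j,j+1)\in\Gamma$)}: Here $U$ has a hole at $(j,j)$ and $x$ at $(j,j+1)$, while $V$ has no diagonal hole. By Lemma~\ref{lem:copy}, $V$, $W$ and $U\cdot x$ pass the same tests. Since $V$ is a state only if $x$ is new, we must show that
\begin{equation}\label{eq:case2}
\psi_{x^-}(U)=[x\text{ new}]\,f_i(U\cdot x).
\end{equation}
If $f_i(U)=0$, both sides vanish by (b) and Lemma~\ref{lem:live}(IV). If $f_i(U)=1$ and $x$ is live, use (a).

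Suppose $f_i(U)=1$ and $x$ is not live, so that the right side is $0$. The box $(j,j+1)$ cannot be read last, so $(j+1,j+1)$ contains a letter $z>x$. This letter is old and live. By (a), it suffices to show that no live letter $y$ satisfies $x<y<z$.

Suppose one does. For each reading $vxz$ of $U$ ending with these two boxes, $vxzy$ is sound by Lemma~\ref{lem:live}(II). Hence $vzxy$ is sound by Theorem~\ref{thm:knuth}, and so is $vzx$. A strictly monotone subword that occurs in $U\cdot x$ but not in $U$ must use the $z$ in $(j+1,j+1)$, since this is the only letter southwest of $(j,j+1)$. It is therefore decreasing. It ends with $zx$, as all letters in columns left of $j+1$ are less than $x$. So it is a subword of one of the words $vzx$. Also, $x$ and $z$ belong to different genes, because $y$ lies between them. Thus $U\cdot x$ is sound and has the same silenced genes as $U$. By Lemma~\ref{lem:live}(III), $x$ is live, a contradiction. This proves \eqref{eq:case2}.

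\smallskip\noindent
{\sf (Case 3: $(j-1,j),(j,j)\in\Gamma$)}: Now $V$ has the diagonal hole, and $U$, $W$ and $V\cdot x$ pass the same tests. We need $\psi_{x^+}(V)=[x\text{ old}]\,f_i(V\cdot x)$. This follows as before if $f_i(V)=0$ or $x$ is live. Otherwise $(j-1,j-1)$ contains a live new letter $z<x$. The argument of Case~2, with rows in place of columns and increasing subwords in place of decreasing ones, shows that no live letter lies between $z$ and $x$. So $\psi_{x^+}(V)=0$ by (a).
\end{proof}

\section{Proof of the LG Genomic Littlewood-Richardson rule (Theorem~\ref{thm:main})}\label{sec:proof}

\begin{lemma}\label{lem:rigid}
$D_\mu D_\kappa=D_\kappa D_\mu$ for all nonempty strict partitions $\mu,\kappa$.
\end{lemma}
\begin{proof}
Put $E=D_\mu D_\kappa-D_\kappa D_\mu$. By Proposition~\ref{prop:commute}, $E$ commutes with $C$.

Say that a skew shape has {\bf type} $(m_1,\dots,m_q;\theta)$ if it consists of $q$ rows of lengths $m_1,\dots,m_q$ followed by the set of boxes $\theta$, where each of the $q$ rows avoids the diagonal and lies strictly north and strictly east of everything after it. The entries of $D_\mu$ count increasing tableaux subject to conditions on the diagonal and the row word. The same holds for $D_\mu D_\kappa$, using the two alphabets one after the other. So the entries of all these matrices depend only on the type.

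For a type $(\mathbf m;\emptyset)$, the entry of $D_\mu D_\kappa$ is
\[\sum_{\mathbf m'+\mathbf m''=\mathbf m}D_\mu(\mathbf m';\emptyset)\,D_\kappa(\mathbf m'';\emptyset),\]
where rows of length zero are ignored. This is symmetric in $\mu$ and $\kappa$. Hence $E$ vanishes on these types.

Suppose $E\ne0$, and let $N$ be the least size of a shape on which $E$ is nonzero. When $|\rho/\lambda|=N+1$, the $(\lambda,\rho)$ entry of $CE=EC$ reduces to
\begin{equation}\label{eq:rec}
\sum_{\lambda^+}\gamma(\lambda^+/\lambda)\,E(\lambda^+,\rho)=\sum_{\rho^-}\gamma(\rho/\rho^-)\,E(\lambda,\rho^-).
\end{equation}
Here $\lambda^+$ adds one box and $\rho^-$ removes one, and $\gamma$ is $1$ for a diagonal box and $2$ for any other box.

Among the types $(\mathbf m;\theta)$ of total size $N$ on which $E\ne0$, choose one with $|\theta|$ least. Then $\theta\neq\emptyset$; let its top row be row $r$. Realize the type by a shape $\nu/\lambda$ in which rows $1,\dots,r-1$ of $\lambda$ and $\nu$ are very long. Let $\rho$ be $\nu$ with one box added to row $r$, and apply \eqref{eq:rec}. Removing the left or the right end of one of the $q$ separate rows gives the same type, so those terms cancel. The term $\rho^-=\nu$ is nonzero. Hence some other term is nonzero.

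We obtain a new shape with $E\ne0$, of type $(\mathbf m;\theta')$ with $|\theta'|=|\theta|$. Its row $r$ is nonempty and ends one column further right, and no lower row of its outer partition has grown. Repeat this step. Row $r$ never has more than $|\theta|$ boxes, so eventually it avoids the diagonal and lies strictly east of all lower rows. It can then be added to the list $\mathbf m$, contradicting the choice of $\theta$.
\end{proof}

\begin{lemma}\label{lem:straight}
$D_\mu(\emptyset,\nu)$ is $1$ if $\nu=\mu$, and $0$ otherwise.
\end{lemma}
\begin{proof}
Let $T\in\QB_\mu(\nu/\emptyset)$. The box $(1,1)$ contains some $u_{1,k}$. Every other letter of family $1$ in $T$ is larger, hence belongs to a smaller gene, hence is unprimed by (B.1). So family $1$ is a shifted diagram with no two boxes in a column, and it lies in row $1$. By (B.1) and (B.3), the row word cannot begin with a letter of a later family. Thus row $1$ is exactly $u_{1,\mu_1},\dots,u_{1,1}$. Deleting it and using induction, row $i$ is $u_{i,\mu_i},\dots,u_{i,1}$ for every $i$. This tableau has no primes and is regulated.
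\end{proof}

\begin{proof}[Conclusion of the proof of Theorem~\ref{thm:main}]
The case $\mu=\emptyset$ is trivial. Put $\xi_\lambda=(-1)^{|\lambda|}[\mathcal O_{Z_\lambda}]$, and define an additive endomorphism of $K^0(Z)$ by
\[d_\mu(\xi_\lambda)=\sum_{\nu_1\le n}D_\mu(\lambda,\nu)\,\xi_\nu.\]
Our matrices only add boxes, so the maps $d_\mu$ commute by Lemma~\ref{lem:rigid}.

The Pieri rule of \cite[Corollary~5.6]{BR}, in the form given in \cite[Proposition~8.6]{PY}, states that
\[c_{\lambda,(m)}^\nu=(-1)^{|\nu|-|\lambda|-m}\,\#\QB_{(m)}(\nu/\lambda)\qquad(1\le m\le n).\]
Content $(m)$ has no couples, so every such tableau is regulated. Thus $d_{(m)}$ is multiplication by $\xi_{(m)}$. These classes generate the ring $K^0(Z)$, because the special Schubert classes generate its associated graded ring $H^\star(Z,\mathbb Z)$ \cite{Pr}. Hence $d_\mu$ is $K^0(Z)$-linear. By Lemma~\ref{lem:straight},
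\[d_\mu(\xi_\lambda)=\xi_\lambda\,d_\mu(1)=\xi_\lambda\,\xi_\mu.\]
Comparing coefficients of $\xi_\nu$ gives the theorem.
\end{proof}

\section{Maximal orthogonal and Lagrangian Grassmannians}\label{sec:OG}

By \cite[Theorem~8.1]{PY}, $|b_{\lambda,\mu}^\nu|=\#\PB_\mu(\nu/\lambda)$. We need only the following facts from \cite[\S7]{PY}. The set $\PB_\mu(\nu/\lambda)$ is contained in $\QB_\mu(\nu/\lambda)$, and in each of its tableaux:
\begin{itemize}
\item[(P.1)] no two boxes of a gene share a row or column; and
\item[(P.2)] every primed box has, weakly southwest of it, a box of a different gene of the same family.
\end{itemize}

Consider the letters of family $i$ in the row word. The {\bf tail} of the family is the longest final segment of these letters that belongs to a single gene. By (P.2), the tails of $T\in\PB_\mu(\nu/\lambda)$ are unprimed. Let $I$ be a set of families having no diagonal box in $T$, and form $T^I$ by priming their tails.

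\begin{proposition}\label{prop:tails}
The map $(T,I)\mapsto T^I$ is an injection into $\QR_\mu(\nu/\lambda)$.
\end{proposition}
\begin{proof}
By (P.1), $T^I$ is increasing, and its diagonal is unprimed. Each of its genotypes comes from a genotype of $T$ by priming letters that are last in their families. So $T^I$ is ballot by Lemma~\ref{lem:last}(I). We recover $I$ as the set of families whose last letter is primed, and then recover $T$ by unpriming their tails.

To check (R.1) and (R.2), let $G=(i,k)$ be mixed in $T^I$.

\smallskip\noindent
{\sf (Case 1: $G$ is mixed in $T$)}: By (P.2) and (B.1), the last $p_G$ in $T$ is followed by some $u_{i,m}$ with $m<k$, and this letter precedes every $u_G$. The tail consists of all the $u_G$'s, so $i\notin I$. Thus $G$ can only silence $B=(i+1,k-1)$, from above, and this happens after $u_{i,m}$ is read. By (B.2) for $T^I$, every letter of $B$ precedes that $u_{i,m}$. By (B.1), these letters are primed.

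\smallskip\noindent
{\sf (Case 2: $G$ is pure in $T$)}: Then $G$ is unprimed in $T$, and it properly contains the tail. The letter of family $i$ just before the tail lies between two $u_G$'s, so by (B.1) it is $p_{i,m}$ with $m>k$. In $T^I$ it follows every $u_G$ and precedes every $p_G$. Thus $G$ can only silence $A=(i-1,k+1)$, from below, and this happens after $p_{i,m}$ is read. By (B.2), every letter of $A$ precedes that $p_{i,m}$. By (B.1), these letters are unprimed.

\smallskip
In both cases the silenced gene satisfies (R.1) and (R.2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounds}]
A tableau with no mixed gene has no silenced gene, so $\QB^\dagger_\mu(\nu/\lambda)\subseteq\QR_\mu(\nu/\lambda)$. Taking $I=\emptyset$ in Proposition~\ref{prop:tails} gives $\PB_\mu(\nu/\lambda)\subseteq\QR_\mu(\nu/\lambda)$. The remaining inclusion holds by definition, and the first three inequalities follow from Theorem~\ref{thm:main}.

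The shape $\nu/\lambda$ has $\ell(\nu)-\ell(\lambda)$ diagonal boxes. So at least $\ell(\lambda)+\ell(\mu)-\ell(\nu)$ families of any $T\in\PB_\mu(\nu/\lambda)$ avoid the diagonal. Counting the pairs $(T,I)$ in Proposition~\ref{prop:tails} gives \eqref{eq:power}.
\end{proof}

\begin{thebibliography}{AHHP}

\bibitem[Ar]{Ar} J.~Arroyo, \emph{Pieri rule for GQs computed via strict decomposition tableaux}, arXiv:2511.05734.

\bibitem[AHHP]{AHHP} J.~Arroyo, Z.~Hamaker, G.~Hawkes and J.~Pan, \emph{Type C $K$-Stanley symmetric functions and Kra\'skiewicz-Hecke insertion}, arXiv:2503.16641.

\bibitem[Br]{Br} M.~Brion, \emph{Positivity in the Grothendieck group of complex flag varieties}, J.~Algebra {\bf 258} (2002), 137--159.

\bibitem[Bu]{Bu} A.~Buch, \emph{A Littlewood-Richardson rule for the $K$-theory of Grassmannians}, Acta Math.\ {\bf 189} (2002), 37--78.

\bibitem[BR]{BR} A.~Buch and V.~Ravikumar, \emph{Pieri rules for the $K$-theory of cominuscule Grassmannians}, J.~Reine Angew.\ Math.\ {\bf 668} (2012), 109--132.

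\bibitem[BS]{BS} A.~Buch and M.~Samuel, \emph{$K$-theory of minuscule varieties}, J.~Reine Angew.\ Math.\ {\bf 719} (2016), 133--171.

\bibitem[CM]{CM} Y.-C.~Chiu and E.~Marberg, \emph{Expanding $K$-theoretic Schur $Q$-functions}, Algebr.\ Comb.\ {\bf 6} (2023), 1419--1445.

\bibitem[CTY]{CTY} E.~Clifford, H.~Thomas and A.~Yong, \emph{$K$-theoretic Schubert calculus for ${\rm OG}(n,2n+1)$ and jeu de taquin for shifted increasing tableaux}, J.~Reine Angew.\ Math.\ {\bf 690} (2014), 51--63.

\bibitem[IN]{IN} T.~Ikeda and H.~Naruse, \emph{$K$-theoretic analogues of factorial Schur $P$- and $Q$-functions}, Adv.\ Math.\ {\bf 243} (2013), 22--66.

\bibitem[KT]{KT} A.~Knutson and T.~Tao, \emph{Puzzles and (equivariant) cohomology of Grassmannians}, Duke Math.~J.\ {\bf 119} (2003), 221--260.

\bibitem[LM]{LM} J.~B.~Lewis and E.~Marberg, \emph{Combinatorial formulas for shifted dual stable Grothendieck polynomials}, Forum Math.\ Sigma {\bf 12} (2024).

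\bibitem[PY]{PY} O.~Pechenik and A.~Yong, \emph{Genomic tableaux}, J.~Algebraic Combin.\ {\bf 45} (2017), 649--685. Numbering follows arXiv:1603.08490v1.

\bibitem[Pr]{Pr} P.~Pragacz, \emph{Algebro-geometric applications of Schur $S$- and $Q$-polynomials}, in Topics in invariant theory, Lecture Notes in Math.\ {\bf 1478}, Springer, 1991, 130--191.

\bibitem[St]{St} J.~Stembridge, \emph{Shifted tableaux and the projective representations of symmetric groups}, Adv.\ Math.\ {\bf 74} (1989), 87--134.

\bibitem[TY]{TY} H.~Thomas and A.~Yong, \emph{A jeu de taquin theory for increasing tableaux, with applications to $K$-theoretic Schubert calculus}, Algebra Number Theory {\bf 3} (2009), 121--148.

\end{thebibliography}

\end{document}
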